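\documentclass{amsart}

\usepackage{amssymb, amsmath}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\lra}{\longrightarrow}
\newcommand{\xra}[1]{\stackrel{#1}{\longrightarrow}}
\newcommand{\pbar}{\bar{p}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Simultaneous desuspension and the homotopy exponent of spherically resolved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At an odd prime $p$, the torsion in the homotopy groups of $S^{2n+1}$ has exponent $p^{n}$, by work of Cohen, Moore, Neisendorfer and Gray. We extend this to every space which is built by fibrations from odd spheres of increasing dimension. If the spheres run from $S^{2m+1}$ to $S^{2n+1}$, then the exponent lies between $p^{n}$ and $p^{\,n+\lfloor (n-m)/(p-1)\rfloor}$, however many spheres there are and however they are twisted. The upper bound holds for the power map on an iterated loop space, and in that form it is attained by Stiefel manifolds. There is a similar upper bound at the prime $2$. The method is to desuspend all of the spheres at once.
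\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

One of the deepest facts known about the homotopy groups of a sphere is the exact bound on their odd torsion. Localize spaces and maps at a prime $p$, and let $\exp_{p}(X)$ be the supremum of those $e$ for which $\pi_{*}(X)$ has an element of order $p^{e}$. For odd $p$, Cohen, Moore and Neisendorfer~\cite{CMN1,CMN2,N} proved that $\exp_{p}(S^{2n+1})\leq n$, and elements found by Gray~\cite{G} give equality. Theriault~\cite{T2} gave a second proof of the upper bound by way of Anick's fibration. The theorem can be read as a statement about the homotopy fiber $W_{n}$ of the double suspension
\[E^{2}\colon S^{2n-1}\lra\Omega^{2}S^{2n+1}.\]
The space $W_{n}$ has exponent $p$, and $n$ double suspensions separate $S^{2n+1}$ from the circle.

After spheres, the natural spaces to consider are iterated sphere bundles. Let $1\leq n_{1}\leq\cdots\leq n_{r}$. We call $X$ \emph{spherically resolved of type} $(n_{1},\ldots,n_{r})$ if there are homotopy fibrations
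\[X_{i-1}\lra X_{i}\lra S^{2n_{i}+1},\qquad 1\leq i\leq r,\]
with $X_{0}=\ast$ and $X_{r}=X$. Examples include $SU(n)$, $Sp(n)$, the complex and quaternionic Stiefel manifolds, and the torsion free mod-$p$ $H$-spaces of low rank~\cite{CHZ}.

Such a space certainly has an exponent. For odd $p$, the exact sequences of the fibrations give $\exp_{p}(X)\leq n_{1}+\cdots+n_{r}$. Theriault~\cite{T1} refined the passage from $X_{i-1}$ to $X_{i}$, so that the loss is governed by the order of the attaching class. Davis and Theriault~\cite{DT} applied this to Lie groups, and Beben~\cite{Be} obtained bounds for Stiefel manifolds of low rank. However, the losses still accumulate from one sphere to the next. For $SU(n)$, the upper bound in~\cite{DT} is $n-1+\nu_{p}((n-1)!)$ when $n<p^{2}+p$ but grows quadratically in $n$ after that, while the lower bound of Davis and Sun~\cite{DS} is $n-1+\nu_{p}(\lfloor n/p\rfloor!)$.

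The purpose of this paper is to show that this accumulation never occurs. The exponent of any spherically resolved space is governed by its top sphere. Let $\pbar=p$ if $p$ is odd, and let $\pbar=4$ if $p=2$.

\begin{theorem}
\label{main}
Let $p$ be any prime and let $X$ be spherically resolved of type $(n_{1},\ldots,n_{r})$. Let $s$ be the number of indices $i$ with $n_{i}=n_{i+1}$, and put
\[\tau=n_{r}+\left\lfloor\frac{n_{r}-n_{1}}{p-1}\right\rfloor+s.\]
Then the $\pbar^{\,\tau}$-power map on $\Omega^{2n_{r}+2}X$ is null homotopic, and $\pbar^{\,\tau}$ annihilates the $p$-torsion in $\pi_{*}(X)$.
\end{theorem}

At odd primes this is complemented by two lower bounds. The first is a short deduction from Thompson's work on spheres~\cite{Th}. The second shows that the middle term of $\tau$ cannot be reduced.

\begin{theorem}
\label{lower}
Let $p$ be odd.
\begin{itemize}
\item[(a)] If $X$ is spherically resolved of type $(n_{1},\ldots,n_{r})$, then $\pi_{*}(X)$ contains an element of order $p^{n_{r}}$.
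\item[(b)] For every $t\geq 0$ there are infinitely many complex Stiefel manifolds $X$ with $n_{r}-n_{1}=t(p-1)$ such that the $p^{\tau-1}$-power map is essential on every iterated loop space of $X$.
\end{itemize}
\end{theorem}

Together these determine the exponent to within a factor of $p/(p-1)$.

\begin{corollary}
\label{exp}
If $p$ is odd and $X$ is spherically resolved of type $n_{1}<\cdots<n_{r}$, then
\[n_{r}\leq\exp_{p}(X)<\frac{p}{p-1}\,n_{r}.\]
\end{corollary}

Theorem~\ref{main} has three features worth noting. First, it uses nothing about the twisting of the fibrations, and no $H$-structure is assumed. Second, when the dimensions are distinct the bound does not involve the number of spheres. Third, the proof is the same at all primes, and its only substantial input is the exponent of $W_{n}$. In Section~\ref{sec:consequences} we apply it to Stiefel manifolds of arbitrary rank. We also use it to bound the $2$-primary exponent of $Spin(n)$, although the standard resolution of that group involves even spheres. The outcome is that the exponents of all the classical groups grow at most linearly with the rank, uniformly in the prime.

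The results also have limits. Theorem~\ref{lower}(b) concerns power maps, and we do not determine where $\exp_{p}(X)$ lies in the interval of Corollary~\ref{exp}. Nothing new is proved about a single sphere. In particular, for $p=2$ and $r=1$ we recover only the bound of James~\cite{J}, and not its improvement by Selick~\cite{S}.

\section{An outline of the proof of Theorem~\ref{main}}
\label{sec:proof}

Here we deduce Theorem~\ref{main} from a structural result, Proposition~\ref{desusp}, whose proof comes later. We first set up notation. Homotopy fibers are always taken over the basepoint, and the signs in fibration sequences are suppressed.

Let $S_{\ell}=S^{2\ell+1}$ if $\ell\geq 1$, and let $S_{\ell}=\ast$ if $\ell\leq 0$. Write $E^{2}\colon S_{\ell-1}\to\Omega^{2}S_{\ell}$ for the double suspension if $\ell\geq 2$, and for the inclusion of the basepoint otherwise. Let $V_{\ell}$ be its homotopy fiber. Thus $V_{\ell}=W_{\ell}$ for $\ell\geq 2$, $V_{1}=\Omega^{3}S^{3}$, and $V_{\ell}=\ast$ for $\ell\leq 0$.

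Fix a spherical resolution of $X$. Let $s_{i}$ be the number of indices $a<i$ with $n_{a}=n_{a+1}$, and define
\[\beta_{i}=\left\lfloor\frac{n_{i}-n_{1}}{p-1}\right\rfloor+s_{i},\qquad \tau_{i}=n_{i}+\beta_{i}.\]
Then $\tau_{1}<\tau_{2}<\cdots<\tau_{r}=\tau$, and
\begin{equation}
\label{weights}
\beta_{b}-\beta_{a}\geq\left\lfloor\frac{n_{b}-n_{a}}{p-1}\right\rfloor\quad\text{if }a<b.
\end{equation}
For $i>1$ let $g_{i}=\tau_{i}-\tau_{i-1}$.

We will construct spaces $X_{i}(k)$ for $k\geq 0$, with $X_{i}(0)=X_{i}$, and maps
\[\sigma\colon X_{i}(k+1)\lra\Omega^{2}X_{i}(k).\]
These play the part of the iterated double desuspensions of $X_{i}$. Given such data for $X_{i-1}$, delay it by $g=g_{i}$ steps by defining
\[Z_{i}(k)=\begin{cases}\Omega^{2k}X_{i-1} & \text{if } 0\leq k\leq g,\\ \Omega^{2g}X_{i-1}(k-g) & \text{if } k\geq g.\end{cases}\]
Let $\zeta\colon Z_{i}(k+1)\to\Omega^{2}Z_{i}(k)$ be the identity if $k<g$, and $\Omega^{2g}\sigma$ if $k\geq g$. For $i=1$ put $Z_{1}(k)=\ast$.

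\begin{proposition}
\label{desusp}
For $1\leq i\leq r$ and $k\geq 0$ there are homotopy fibrations
\[F_{i}(k)\lra X_{i}(k+1)\xra{\sigma}\Omega^{2}X_{i}(k),\]
with $X_{i}(0)=X_{i}$, which have the following properties.
\begin{itemize}
\item[(a)] There is a homotopy equivalence
\[F_{i}(k)\simeq\prod_{a}\Omega^{2(\tau_{i}-\tau_{a})}V_{\ell(a)},\qquad \ell(a)=\tau_{i}-\beta_{a}-k,\]
where the product is over those $a\leq i$ for which $1\leq\ell(a)\leq n_{a}$.
\item[(b)] There are homotopy fibrations $Z_{i}(k)\xra{\iota}X_{i}(k)\lra S_{n_{i}-k}$ and homotopy commutative squares
\[\xymatrix{Z_{i}(k+1)\ar[r]^-{\iota}\ar[d]^{\zeta} & X_{i}(k+1)\ar[d]^{\sigma}\\
\Omega^{2}Z_{i}(k)\ar[r]^-{\Omega^{2}\iota} & \Omega^{2}X_{i}(k).}\]
\end{itemize}
\end{proposition}

Say that a loop space $L$ is \emph{annihilated by} $m$ if its $m^{th}$-power map is null homotopic. Equivalently, $m$ annihilates the group $[A,L]$ for every pointed $CW$-complex $A$. Lemma~\ref{Vfacts} recalls that $\Omega V_{\ell}$ is annihilated by $\pbar$. By part~(a), so is $\Omega F_{i}(k)$.

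\begin{proof}[Proof of Theorem~\ref{main}]
Write $x_{+}=\max(x,0)$. We claim that
\begin{equation}
\label{claim}
\Omega^{2(n_{i}-k)_{+}+2}X_{i}(k)\ \text{ is annihilated by }\ \pbar^{\,(\tau_{i}-k)_{+}}
\end{equation}
for all $i$ and $k$. The case $i=r$, $k=0$ is the first assertion of the theorem. The proof is by induction on $i$.

Suppose first that $k\geq n_{i}$. Then $X_{i}(k)\simeq Z_{i}(k)$ by Proposition~\ref{desusp}(b), and this is a point if $i=1$. Let $i>1$ and $g=g_{i}$. If $k\leq g$, then $\Omega^{2}X_{i}(k)\simeq\Omega^{2k+2}X_{i-1}$, where $k\geq n_{i-1}$ and $\tau_{i}-k\geq\tau_{i-1}$. If $k\geq g$, then $\Omega^{2}X_{i}(k)\simeq\Omega^{2g+2}X_{i-1}(k-g)$, where $g\geq n_{i-1}-(k-g)$ and $\tau_{i}-k=\tau_{i-1}-(k-g)$. In either case~(\ref{claim}) follows from the inductive hypothesis.

For $k<n_{i}$ use descending induction on $k$. Put $j=2(n_{i}-k)\geq 2$. For any $A$ there is an exact sequence of groups
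\[[A,\Omega^{j}X_{i}(k+1)]\lra[A,\Omega^{j+2}X_{i}(k)]\lra[A,\Omega^{j-1}F_{i}(k)].\]
The left group is annihilated by $\pbar^{\,\tau_{i}-k-1}$ and the right group by $\pbar$. This proves~(\ref{claim}).

It remains to show that $\pbar^{\,\tau_{i}}$ annihilates the torsion in $\pi_{t}(X_{i})$ for every $t$. For $t\geq 2n_{i}+2$ this follows from~(\ref{claim}). If $t\leq 2n_{i}+1$, then $\pi_{t}(S^{2n_{i}+1})$ is torsion free, so a torsion class in $\pi_{t}(X_{i})$ is the image of some $y\in\pi_{t}(X_{i-1})$. If $t$ is even, then $\pi_{t}(X_{i-1})$ is a torsion group. If $t$ is odd, then the kernel of $\pi_{t}(X_{i-1})\to\pi_{t}(X_{i})$ is a quotient of the torsion group $\pi_{t+1}(S^{2n_{i}+1})$. In both cases $y$ is a torsion class, and induction on $i$ completes the proof.
\end{proof}

Some comments may help to explain Proposition~\ref{desusp}. The space $X_{i}(k)$ is again built from looped spheres, with $S_{n_{a}}$ replaced by $S_{\ell(a)}$ as soon as $\ell(a)<n_{a}$. So the top sphere is desuspended first, and the lower spheres join in after suitable delays. The essential point is that the fiber at each step is a \emph{product} of the spaces $\Omega^{j}V_{\ell}$. A twisted product could cost a factor of $\pbar$ for each sphere, whereas a product costs a single factor.

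The twisting is avoided because a sphere is attached along a homotopy class in a low stem, and such a class desuspends a long way. The delays $\beta_{a}$ ensure that each attaching class continues to desuspend for as long as it is needed.

Section~\ref{sec:background} contains two background lemmas. Section~\ref{sec:lifting} proves the lifting lemma which drives the construction, and Section~\ref{sec:desusp} proves Proposition~\ref{desusp}. Theorem~\ref{lower} is proved in Section~\ref{sec:lower}, and the applications are in Section~\ref{sec:consequences}.

\section{Background results}
\label{sec:background}

We need two known properties of the double suspension.

\begin{lemma}
\label{Vfacts}
Let $\ell\geq 1$. Then $\pi_{j}(V_{\ell})=0$ for $1\leq j\leq 2\ell p-4$, and $\Omega V_{\ell}$ is annihilated by $\pbar$.
\end{lemma}

\begin{proof}
The basepoint component of $V_{1}=\Omega^{3}S^{3}$ is homotopy equivalent to $W_{1}$, so both statements concern $W_{\ell}$. It is classical that $W_{\ell}$ is $(2\ell p-4)$-connected; see for example~\cite{C}. For odd $p$, the $p^{th}$-power map on $W_{\ell}$ is null homotopic by~\cite{CMN2,N}; see also~\cite[Theorem 8.1]{T2}. For $p=2$, the $4^{th}$-power map on $\Omega W_{\ell}$ is null homotopic by~\cite[Theorem 1.5]{T3}.
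\end{proof}

The next lemma is the source of the product decompositions. Write $\mathrm{Fib}(f)$ for the homotopy fiber of $f$.

\begin{lemma}
\label{square}
Let $A\xra{e}B\xra{\lambda}C\xra{c}D$ be pointed maps. The map $\mathrm{Fib}(\lambda e)\to\mathrm{Fib}(c\lambda)$ induced by the square
\[\xymatrix{A\ar[r]^{\lambda e}\ar[d]^{e} & C\ar[d]^{c}\\ B\ar[r]^{c\lambda} & D}\]
has homotopy fiber $\mathrm{Fib}(e)\times\Omega\mathrm{Fib}(c)$.
\end{lemma}

\begin{proof}
The space in question is the total homotopy fiber of the square. It is therefore also the homotopy fiber of the induced map $\mathrm{Fib}(e)\to\mathrm{Fib}(c)$. Regarded as a morphism from the arrow $e$ to the arrow $c$, the square factors through the identity arrow of $B$. So $\mathrm{Fib}(e)\to\mathrm{Fib}(c)$ factors through a contractible space, and the result follows.
\end{proof}

\section{A lifting lemma}
\label{sec:lifting}

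In this section we fix $i<r$ and assume that Proposition~\ref{desusp} has been proved for $X_{1},\ldots,X_{i}$. Note that the next lemma lifts a map defined on all of $\Omega^{2}S_{\ell}$, and not only on its bottom cell.

\begin{lemma}
\label{lifting}
Let $b>i$, put $g=\tau_{b}-\tau_{i}$, and suppose that $0\leq k<n_{b}-g$. Then for every map $x\colon S_{n_{b}-k-g}\to\Omega^{2g-1}X_{i}(k)$ there is a lift
\[\xymatrix{ & \Omega^{2g-1}X_{i}(k+1)\ar[d]^{\Omega^{2g-1}\sigma}\\
\Omega^{2}S_{n_{b}-k-g}\ar[r]^-{\Omega^{2}x}\ar@{-->}[ur] & \Omega^{2g+1}X_{i}(k).}\]
\end{lemma}

\begin{proof}
\textit{Case 1: $g\geq 2$.} Let $\delta\colon\Omega^{3}X_{i}(k)\to F_{i}(k)$ be the connecting map for $\sigma$. The lift exists if $\Omega^{2g-2}\delta\circ\Omega^{2}x$ is null homotopic. Since $g\geq 2$, this composite is obtained by double looping
\[\Omega^{2g-4}\delta\circ x\colon S_{n_{b}-k-g}\lra\Omega^{2g-4}F_{i}(k).\]
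The latter map represents an element of $\pi_{2(n_{b}-k)-3}(F_{i}(k))$, and $2(n_{b}-k)-3>0$. We show that this group is zero.

By Proposition~\ref{desusp}(a), and the identity $\tau_{i}-\tau_{a}-k=\ell(a)-n_{a}$, it is a direct sum of groups
\[\pi_{2(n_{b}-n_{a}+\ell)-3}(V_{\ell}),\qquad \ell=\ell(a)=\tau_{i}-\beta_{a}-k.\]
The hypothesis on $k$ says that $k<\tau_{i}-\beta_{b}$. Hence $\ell>\beta_{b}-\beta_{a}$, and~(\ref{weights}) gives $\ell(p-1)\geq n_{b}-n_{a}+1$. Therefore
\[2(n_{b}-n_{a}+\ell)-3\leq 2\ell p-5,\]
and each summand vanishes by Lemma~\ref{Vfacts}.

\textit{Case 2: $g=1$.} Then $b=i+1$. By the definition of $\tau_{b}$, either $n_{b}=n_{i}$, or $n_{b}=n_{i}+1$ and $p$ is odd. In both situations $\pi_{2(n_{b}-k)}(S_{n_{i}-k})=0$. The map $x$ is adjoint to an element of $\pi_{2(n_{b}-k)}(X_{i}(k))$. So Proposition~\ref{desusp}(b) shows that $x\simeq\Omega\iota\circ y$ for some map
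\[y\colon S_{n_{b}-k-1}\lra\Omega Z_{i}(k).\]
By the square in Proposition~\ref{desusp}(b), it suffices to lift $\Omega^{2}y$ through $\Omega\zeta$.

If $i=1$ or $k<g_{i}$, then $\zeta$ is an identity map and there is nothing to prove. Otherwise put $k'=k-g_{i}$ and $g'=g_{i}+1=\tau_{b}-\tau_{i-1}$. Then $0\leq k'<n_{b}-g'$, and $y$ is a map
\[S_{n_{b}-k'-g'}\lra\Omega^{2g'-1}X_{i-1}(k').\]
Also $\Omega\zeta=\Omega^{2g'-1}\sigma$. Since $g'\geq 2$, the lift exists by Case~1 applied to $X_{i-1}$.
\end{proof}

\section{Desuspensions}
\label{sec:desusp}

We now construct the spaces $X_{i}(k)$.

\begin{proof}[Proof of Proposition~\ref{desusp}]
For $i=1$, take $X_{1}(k)=S_{n_{1}-k}$ and $\sigma=E^{2}$. Then $F_{1}(k)=V_{n_{1}-k}$, which agrees with~(a) because $\beta_{1}=0$. Part~(b) is trivial.

Let $i>1$ and assume the result for smaller indices. Write $n=n_{i}$ and $g=g_{i}$. For $k\geq 1$ the spaces $Z_{i}(k)$ and the maps $\zeta$ have evident deloopings, namely
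\[Y(k)=\begin{cases}\Omega^{2k-1}X_{i-1} & \text{if } 1\leq k\leq g,\\ \Omega^{2g-1}X_{i-1}(k-g) & \text{if } k\geq g,\end{cases}\qquad c_{k}\colon Y(k+1)\lra\Omega^{2}Y(k).\]
Here $c_{k}$ is the identity if $k<g$, and $\Omega^{2g-1}\sigma$ if $k\geq g$.

We inductively define maps $\lambda_{k}\colon\Omega^{2}S_{n-k+1}\to Y(k)$ for $k\geq 1$, and set
\[x_{k}=\lambda_{k}\circ E^{2}\colon S_{n-k}\lra Y(k).\]
The map $\lambda_{1}$ is taken from the homotopy fibration sequence
\begin{equation}
\label{given}
\Omega^{2}X_{i-1}\lra\Omega^{2}X_{i}\lra\Omega^{2}S_{n}\xra{\lambda_{1}}\Omega X_{i-1}
\end{equation}
supplied by the spherical resolution. Given $\lambda_{k}$, let $\lambda_{k+1}$ be any lift of $\Omega^{2}x_{k}$ through $c_{k}$. If $k<g$, such a lift exists because $c_{k}$ is the identity. If $k\geq n$, it exists because $S_{n-k}$ is a point. If $g\leq k<n$, it exists by Lemma~\ref{lifting}, applied to $X_{i-1}(k-g)$ with $b=i$.

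For $k\geq 1$ define
\[X_{i}(k)=\mathrm{Fib}(x_{k}).\]
Since $\Omega Y(k)=Z_{i}(k)$, this gives the homotopy fibration in~(b). For $k=0$ that fibration is the given one.

Next we define $\sigma$ and identify its fiber. For $k=0$, let $\sigma$ be the natural map
\[X_{i}(1)=\mathrm{Fib}(\lambda_{1}\circ E^{2})\lra\mathrm{Fib}(\lambda_{1})\simeq\Omega^{2}X_{i},\]
where the equivalence comes from~(\ref{given}). Its homotopy fiber is $V_{n}$. For $k\geq 1$, apply Lemma~\ref{square} to the sequence
\[S_{n-k-1}\xra{E^{2}}\Omega^{2}S_{n-k}\xra{\lambda_{k+1}}Y(k+1)\xra{c_{k}}\Omega^{2}Y(k).\]
We have $\lambda_{k+1}\circ E^{2}=x_{k+1}$ and $c_{k}\circ\lambda_{k+1}\simeq\Omega^{2}x_{k}$. So we obtain a map
\[\sigma\colon X_{i}(k+1)=\mathrm{Fib}(x_{k+1})\lra\mathrm{Fib}(\Omega^{2}x_{k})\cong\Omega^{2}X_{i}(k)\]
with homotopy fiber $V_{n-k}\times\Omega\mathrm{Fib}(c_{k})$. Altogether,
\[F_{i}(k)\simeq\begin{cases}V_{n-k} & \text{if } 0\leq k<g,\\ V_{n-k}\times\Omega^{2g}F_{i-1}(k-g) & \text{if } k\geq g.\end{cases}\]

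This gives~(a). The factor $V_{n-k}$ is the one indexed by $a=i$. If $k<g$ and $a<i$, then $\tau_{i}-\beta_{a}-k>\tau_{i-1}-\beta_{a}\geq n_{a}$, so $a$ contributes no factor. If $k\geq g$, the factors with $a<i$ are supplied by induction, since $\tau_{i-1}-(k-g)=\tau_{i}-k$ and $g+\tau_{i-1}-\tau_{a}=\tau_{i}-\tau_{a}$.

Finally, the square in~(b) expresses the naturality of the connecting map in a fibration sequence. For $k=0$ use~(\ref{given}). For $k\geq 1$ use the square in Lemma~\ref{square}, noting that $\Omega c_{k}=\zeta$. The identification $\mathrm{Fib}(\Omega^{2}x_{k})\cong\Omega^{2}\mathrm{Fib}(x_{k})$ moves one loop coordinate past two others. This is an even permutation, so it does not change any homotopy class.
\end{proof}

\section{Lower bounds}
\label{sec:lower}

In this section $p$ is odd and $K$ denotes $p$-adic complex $K$-theory. We use Bousfield's functor $\Phi$ from pointed spaces to $K(1)$-local spectra~\cite{Bo1,Bo2}. It preserves homotopy fibrations and products. In particular, if some iterated loop space of $X$ is annihilated by $p^{e}$, then so is the spectrum $\Phi X$. We also need the following known results.
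\begin{itemize}
\item[(i)] $\Phi S^{2n+1}$ is the $K(1)$-localization of the Moore spectrum $S^{2n}\cup_{p^{n}}e^{2n+1}$. This is Thompson's theorem~\cite{Th}; see also~\cite{Bo2}.
\item[(ii)] If some iterated loop space of $X$ is annihilated by a power of $p$, then $\pi_{t}(\Phi X)$ is the $v_{1}$-periodic homotopy group $v_{1}^{-1}\pi_{t}(X)$, and this is a direct limit of homotopy groups $\pi_{t'}(X)$ with $t'\to\infty$~\cite{DM,D,Bo2}.
\item[(iii)] Let $M_{n}=x\Z_{p}[x]/(x^{n})$, with $\psi^{p}f(x)=f((1+x)^{p}-1)$. This is the module of primitives in $K^{1}(SU(n))$. There is an isomorphism $K^{1}(\Phi SU(n))\cong M_{n}/\psi^{p}M_{n}$, natural for the inclusions $SU(j)\to SU(n)$~\cite[Theorem 8.1]{Bo2}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{lower}(a)]
By~(i) and induction on $i$, the groups $K_{*}(\Phi X_{i})$ are finite and are concentrated in even degrees. Hence $K_{*}(\Phi X)\to K_{*}(\Phi S^{2n_{r}+1})$ is onto.

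Let $u$ be a topological generator of $\Z_{p}^{\times}$. A $K(1)$-local spectrum $E$ of finite exponent is the fiber of $\psi^{u}-1$ on $K\wedge E$. If $K_{*}(E)$ is concentrated in even degrees, it follows that $\pi_{2k-1}(E)$ is the cokernel of $\psi^{u}-1$ on $K_{2k}(E)$. Taking $k=n_{r}$ gives an epimorphism of finite groups
\[\pi_{2n_{r}-1}(\Phi X)\lra\pi_{2n_{r}-1}(\Phi S^{2n_{r}+1})\cong\Z/p^{n_{r}}.\]
So $\pi_{*}(\Phi X)$ has an element of order $p^{n_{r}}$. By Theorem~\ref{main} and~(ii), so does $\pi_{*}(X)$.
\end{proof}

For $1\leq j\leq d$, the Stiefel manifold $SU(d+1)/SU(j)$ is spherically resolved of type $(j,j+1,\ldots,d)$. For $t\geq 0$ define the integer
\[R_{t}(j)=\frac{j}{j+pt}\binom{j+pt}{t}.\]

\begin{proposition}
\label{sharp}
Let $d=j+t(p-1)$ and $X=SU(d+1)/SU(j)$. If $R_{t}(j)$ is prime to $p$, then the identity map of $\Omega^{N}X$ has order exactly $p^{d+t}$ for every $N\geq 2d+2$.
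\end{proposition}

\begin{proof}
The upper bound is Theorem~\ref{main}. For the lower bound, observe that $x^{j}\in M_{d+1}$ restricts to zero in $M_{j}$. By~(iii) and the fibration $SU(j)\to SU(d+1)\to X$, its class in $M_{d+1}/\psi^{p}M_{d+1}$ is in the image of $K^{1}(\Phi X)$. It therefore suffices to show that this class has order at least $p^{d+t}$.

The operation $\psi^{p}$ is rationally invertible, and $(\psi^{p})^{-1}x^{j}=y^{j}$, where $y$ is the power series determined by $x=(1+y)^{p}-1$. So it suffices to show that the coefficient of $x^{d}$ in $y^{j}$ has $p$-adic valuation $-(d+t)$.

Adjoin an element $\varpi$ with $\varpi^{p-1}=p$, and substitute $y=\varpi v$ and $x=\varpi^{p}z$. The relation becomes
\[z=v+v^{p}+\sum_{a=2}^{p-1}\binom{p}{a}\varpi^{a-p}v^{a}.\]
Every coefficient in the last sum is divisible by $\varpi$. Hence $v\in\Z_{p}[\varpi][[z]]$, and $v+v^{p}\equiv z$ modulo $\varpi$. By Lagrange inversion, the coefficient of $z^{d}$ in $v^{j}$ is congruent to $(-1)^{t}R_{t}(j)$, so it is a unit. The coefficient of $x^{d}$ in $y^{j}$ is this unit multiplied by $\varpi^{j-pd}=p^{-(d+t)}$.
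\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}(b)]
For fixed $t$, the function $R_{t}(j)$ is a polynomial in $j$ of degree $t$ with leading coefficient $1/t!$. Its $t^{th}$ finite difference is therefore $1$. Consequently, among any $t+1$ consecutive positive integers $j$ there is one for which $R_{t}(j)$ is prime to $p$. Proposition~\ref{sharp} applies to each such $j$, and in that case $\tau=d+t$. If the $p^{\tau-1}$-power map were null homotopic on some iterated loop space, it would remain so after further looping, contrary to the proposition.
\end{proof}

\section{Consequences}
\label{sec:consequences}

We finish with applications to Stiefel manifolds and Lie groups. The space $SU(n)/SU(n-k)$ has type $(n-k,\ldots,n-1)$. The space $Sp(n)/Sp(n-k)$ has type $(2n-2k+1,2n-2k+3,\ldots,2n-1)$. At odd primes $SO(2n+1)/SO(2n-2k+1)$ has this second type as well, since $SO(2m+1)/SO(2m-1)$ is then homotopy equivalent to $S^{4m-1}$. Theorem~\ref{main} gives the following, with no restriction on the rank.

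\begin{corollary}
\label{stiefel}
Let $p$ be any prime.
\begin{itemize}
\item[(a)] For $1\leq k<n$, the $p$-torsion in $\pi_{*}(SU(n)/SU(n-k))$ is annihilated by $\pbar^{\,e}$, where $e=n-1+\lfloor(k-1)/(p-1)\rfloor$.
\item[(b)] For $1\leq k\leq n$, the $p$-torsion in $\pi_{*}(Sp(n)/Sp(n-k))$ is annihilated by $\pbar^{\,e}$, where $e=2n-1+\lfloor(2k-2)/(p-1)\rfloor$. If $p$ is odd, the same holds for $SO(2n+1)/SO(2n-2k+1)$.
\end{itemize}
\end{corollary}

This leaves the orthogonal groups at the prime $2$. We compare them with the unitary groups by means of the Cartan map. Harris~\cite{H} used that map to obtain splittings at odd primes, and the argument below measures the failure of his splitting at $2$. No attempt is made to optimize the constants.

Localize at $2$, and let $[d]$ denote the self-map of degree $d$ on a sphere. By James~\cite{J}, twice any element in the homotopy of an odd sphere is a suspension. Hence
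\begin{equation}
\label{james}
2[d]_{*}=2d\quad\text{on the homotopy groups of an odd sphere.}
\end{equation}
In particular, $4$ annihilates the kernel and the cokernel of $[2]_{*}$.

For $m\geq 1$ put $T=SO(2m+1)/SO(2m-1)$ and $U=SU(2m+1)/SU(2m-1)$. Let $j\colon T\to U$ be the inclusion, and let $\rho$ denote complex conjugation.

\begin{lemma}
\label{layer}
In degrees at least $2$, the kernel of $j_{*}\colon\pi_{*}(T)\to\pi_{*}(U)$ is annihilated by $2^{18}$, and $2^{8}(1+\rho_{*})$ maps $\pi_{*}(U)$ into the image of $j_{*}$.
\end{lemma}

\begin{proof}
The space $T$ is the unit tangent bundle $S^{2m-1}\to T\xra{q}S^{2m}$, whose boundary homomorphism satisfies $\partial E=[2]_{*}$. Let $E$, $H$ and $P$ be the maps in the $EHP$ sequence for $S^{2m-1}$, and put
\[h=Hq_{*}\colon\pi_{t}(T)\lra\pi_{t}(S^{4m-1}).\]

We first show that $16$ annihilates the kernel and cokernel of $h$. If $h(x)=0$, then $q_{*}x=Ey$ for some $y$, and $[2]_{*}y=0$. So $4y=0$ and $4x$ comes from the fiber. As the cokernel of $\partial$ is annihilated by $4$, we obtain $16x=0$. Next let $v\in\pi_{t}(S^{4m-1})$. Then $[2]_{*}Pv=\partial EPv=0$, so $4Pv=0$ and $4v=Hy$ for some $y$. By~(\ref{james}), $\partial(4y-E(2\partial y))=0$. Thus $4y-E(2\partial y)=q_{*}x$ for some $x$, and $h(x)=16v$.

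In particular, there is a map $f\colon S^{4m-1}\to T$ such that $q\circ f$ has Hopf invariant $16$. Since $H$ commutes with composition on the right by suspensions, $hf_{*}(2v)=32v$ for all $v$. For any $x\in\pi_{t}(T)$, the element $32x-f_{*}(2h(x))$ is therefore in the kernel of $h$. Hence $2^{9}x$ is in the image of $f_{*}$.

The mapping cone of $q$ is the Thom space of the tangent bundle of $S^{2m}$. The Thom class restricts to twice a generator on $S^{2m}$, and its square is twice a generator. Pulling back to the mapping cone of $q\circ f$ gives $2\deg f=\pm 4\cdot 16$. So $f$ has degree $\pm 32$.

Now consider the bundle $S^{4m-1}\xra{i}U\to S^{4m+1}$. Its restriction to $S^{2m}$ is the sphere bundle of the complexified tangent bundle. This restriction is trivialized by a null homotopy of $S^{2m}\to S^{4m+1}$, and so $j\simeq i\circ j'$ for a map $j'\colon T\to S^{4m-1}$. The preimages of a point under $j'$ correspond to the zeros of the imaginary part of a section. That imaginary part is a vector field on $S^{2m}$, so $j'$ has degree $\pm 2$. Thus $j'\circ f$ has degree $\pm 2^{6}$. By~(\ref{james}), $2^{7}$ annihilates the kernel and cokernel of $(j'\circ f)_{*}$. Consequently $2^{7}$ annihilates the cokernel of $j'_{*}$, and $2^{16}$ annihilates its kernel.

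As $\pi_{4m}(S^{4m-1})\cong\Z/2$, the degree $2$ map on $S^{4m+1}$ lifts to $U$. So $4$ annihilates the kernel of $i_{*}$, and the first assertion follows. Finally, $\rho$ covers a map of degree $-1$ on $S^{4m+1}$. By~(\ref{james}), $2(1+\rho_{*})$ takes values in the image of $i_{*}$. Multiplying by $2^{7}$ gives the second assertion.
\end{proof}

\begin{proposition}
\label{orthogonal}
For $t\geq 3$, the kernel of $\pi_{t}(SO(2m+1))\to\pi_{t}(SU(2m+1))$ is annihilated by $2^{54m}$.
\end{proposition}

\begin{proof}
Let $Q_{m}=SU(2m+1)/SO(2m+1)$, so that $Q_{0}$ is a point. There is an exact sequence
\[\pi_{t}(T)\xra{j_{*}}\pi_{t}(U)\lra\pi_{t}(Q_{m},Q_{m-1})\lra\pi_{t-1}(T)\xra{j_{*}}\pi_{t-1}(U)\]
which is compatible with $\rho$. By Lemma~\ref{layer}, $2^{26}(1+\rho_{*})=0$ on $\pi_{t}(Q_{m},Q_{m-1})$ for $t\geq 3$.

Define $\kappa\colon Q_{m}\to Q_{m}$ by $\kappa[A]=[A\rho(A)^{-1}]$. The map
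\[Q_{m}\times Q_{m}\lra Q_{m},\qquad([A],[B])\longmapsto[A\rho(A)^{-1}\rho(B)],\]
restricts to $\kappa$ and $\rho$ on the two axes and to the identity on the diagonal. It is compatible with the inclusion of $Q_{m-1}$. So $\kappa_{*}=1-\rho_{*}$ on $\pi_{t}(Q_{m},Q_{m-1})$, and hence $2^{26}\kappa_{*}=2^{27}$. Thus $2^{27}$ annihilates the kernel and cokernel of $\kappa_{*}$ on these relative groups.

Let $L_{m}$ be the homotopy fiber of $\kappa$ on $Q_{m}$. It follows that $2^{54}$ annihilates $\pi_{t}(L_{m},L_{m-1})$ for $t\geq 3$. By induction, $2^{54m}$ annihilates $\pi_{t}(L_{m})$, and so it annihilates the cokernel of $\kappa_{*}$ on $\pi_{t+1}(Q_{m})$. But $\kappa$ factors through the projection $SU(2m+1)\to Q_{m}$. The kernel in the statement is therefore a quotient of this cokernel.
\end{proof}

\begin{theorem}
\label{classical}
Let $G$ be $SU(n)$, $Sp(n)$ or $Spin(n)$, and suppose that $G$ is simply connected of rank $\ell$. Then $\exp_{p}(G)\leq 64\ell$ at every prime $p$.
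\end{theorem}

\begin{proof}
Corollary~\ref{stiefel} covers $SU(n)$ and $Sp(n)$. It also gives $\exp_{p}(Spin(2m+1))\leq 3m$ for odd $p$, and $\exp_{2}(SU(2m+1))\leq 8m$. With Proposition~\ref{orthogonal}, the last bound implies that $\exp_{2}(Spin(2m+1))\leq 62m$.

For the remaining groups use the fibration $Spin(2m+1)\to Spin(2m+2)\to S^{2m+1}$. If $x\in\pi_{t}(Spin(2m+2))$ is a torsion class, then $\pbar^{\,m}x$ is the image of a class in $\pi_{t}(Spin(2m+1))$. That class is torsion, by the parity argument at the end of the proof of Theorem~\ref{main}. Hence $\exp_{p}(Spin(2m+2))\leq 64m$.
\end{proof}

\end{document}
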